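\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Small periodic inclusions and application to the generic non-degeneracy of the spectral edges of a periodic medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract:} We prove the spectral edge conjecture for periodic Schr\"odinger operators in every dimension. For a generic potential with a prescribed lattice of periods, every edge of the spectrum is attained by a single band function, at finitely many quasimomenta, and with a definite Hessian. An arbitrary smooth periodic metric and magnetic potential are allowed. The same conclusion holds at the positive edges of the conductivity operator with a generic scalar conductivity, and of the Maxwell operator with a generic scalar permittivity. For these two operators we recover the polarization of a Bloch wave from its response to a periodic set of inclusions which shrink to points. For $-\Delta+V$ we also show that generically each edge is attained only at one pair $\pm k$, and that the band functions are Morse functions wherever they are simple.

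\vspace{11pt}

\noindent
{\bf AMS:} 35J10; 35P05; 35Q61; 35B25; 47A55; 78A48

\section{Introduction}\label{introd}

We consider waves in a periodic medium at energies close to an edge of the spectrum. One expects such waves to behave as in a homogeneous medium described by an effective mass tensor, which is the inverse of the Hessian of a band function at its extremum. This description requires the extremum to be simple and non-degenerate. That hypothesis is made, for example, in the homogenization near an internal edge of Birman and Suslina \cite{BiSu06} and in the Green function asymptotics of Kuchment and Raich \cite{KuRa12}. It also underlies the internal Lifshits tails of Klopp \cite{Kl99}. Our purpose is to show that it holds for a generic medium.

We fix an integer $d\ge2$ and a lattice $\Gamma\subseteq\R^d$ of rank $d$. We set $\T\equiv\R^d/\Gamma$, and we denote by $\Gamma^*$ the lattice of those $\gamma$ for which $e^{i\gamma\cdot x}$ is $\Gamma$-periodic. The medium depends on a real function $V\in C^\infty(\T)$ in one of the following three ways.
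\begin{enumerate}
\item[(S)] The Schr\"odinger operator $H_V\equiv(-i\nabla-A)\cdot G(-i\nabla-A)+V$. Here $G$ is a real symmetric positive definite matrix and $A$ is a real vector field.
\item[(C)] The conductivity operator $H_V\equiv-G\dv(e^V\nabla)$. Here $G$ is a positive function.
\item[(M)] The Maxwell operator $H_V\equiv e^V\curl G\curl$, with $d=3$. Here $G$ is a positive function, $e^{-V}$ is the permittivity, and $1/G$ is the permeability.
\end{enumerate}
The coefficients $G$ and $A$ are smooth and $\Gamma$-periodic, and they are never perturbed. In particular, (M) includes non-magnetic isotropic photonic crystals (cf.~Kuchment \cite{Ku01}). We set $\J\equiv\R$ in case (S), and $\J\equiv\,]0,+\infty[$ in cases (C) and (M).

For $k\in\R^d$, let $H(k,V)$ be the operator $e^{-ik\cdot x}H_Ve^{ik\cdot x}$ acting on periodic functions. Its spectrum in $\J$ is discrete, and its eigenvalues, regarded as functions of $k$, are the band functions. They are $\Gamma^*$-periodic, and their values fill the part of the spectrum $\sigma(H_V)$ which lies in $\J$.

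\begin{definition}\label{def:edge}
A number $\lambda\in\sigma(H_V)\cap\J$ is an \emph{edge} if it is an endpoint of an open interval which does not meet $\sigma(H_V)$. An edge $\lambda$ is \emph{regular} if the following conditions hold.
\begin{enumerate}
\item[(a)] Whenever $\lambda$ is an eigenvalue of $H(k,V)$, it is a simple one.
\item[(b)] This happens for finitely many $k$ modulo $\Gamma^*$.
\item[(c)] At each such $k$, the Hessian of the band function is definite.
\end{enumerate}
\end{definition}

The problem which we study is the following.
\begin{equation}\label{question}
\text{Are all the edges of $H_V$ regular when $V$ is generic?}
\end{equation}

The affirmative answer is known as the spectral edge conjecture (see Kuchment \cite[Conjecture 5.25]{Ku16}). We recall the closest results known to us. The bottom of the spectrum of $-\Delta+V$ is always regular (Kirsch and Simon \cite{KiSi87}), whereas with a magnetic potential it may be degenerate (Shterenberg \cite{Sh05}). Colin de Verdi\`ere \cite{Co91} has studied small generic potentials in the plane. Klopp and Ralston \cite{KlRa00} have proved that (a) is generic for Schr\"odinger operators. For $d=2$, Filonov and Kachkovskiy \cite{FiKa18} have proved (b) without any genericity assumption, and Parnovski and Shterenberg \cite{PaSh17} have obtained (c) by a small perturbation which is periodic only with respect to a sublattice of $\Gamma$. For discrete operators the conjecture can fail \cite{FiKa18}, and it has been examined by algebraic methods by Do, Kuchment, and Sottile \cite{DoKuSo20}. For the Maxwell system, gaps have been constructed by Filonov \cite{Fi03}, and Augenstein \cite{Au26} has certified by computer a non-degenerate edge of one discretized crystal. We know of no earlier proof that (c) is generic for a fixed lattice, in any dimension $d\ge2$.

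We answer \eqref{question} in the sense of both category and measure. Let $\{W_n\}_{n\ge1}$ be the real trigonometric basis of $L^2(\T)$. Let $V_0\in C^\infty(\T)$ be real, and let $\delta_n>0$ satisfy $\sum_n\delta_n\|W_n\|_{C^l}<+\infty$ for all $l$. We set
\begin{equation}\label{random}
V=V_0+\sum_{n\ge1}\delta_nt_nW_n\,,
\end{equation}
where the $t_n$ are independent and uniformly distributed in $[-1,1]$. We say that a property holds \emph{almost surely} if it has probability one for every choice of $V_0$ and $\{\delta_n\}$. We say that it is \emph{generic} if, in addition, it holds on a dense $G_\delta$ subset of $C^\infty(\T)$.

\begin{theorem}\label{thm:main}
In each of the cases {\rm(S)}, {\rm(C)}, {\rm(M)}, the following properties are generic.
\begin{enumerate}
\item[(i)] Every edge of $H_V$ is regular.
\item[(ii)] Every local extremum of a band function, at which the eigenvalue is simple and belongs to $\J$, has a definite Hessian.
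\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:morse}
For $H_V=-\Delta+V$, the following properties are also generic.
\begin{enumerate}
\item[(i)] If an edge is attained at $k$ and at $k'$, then $k'=\pm k$ modulo $\Gamma^*$.
\item[(ii)] Every critical point of a band function, at which the eigenvalue is simple, has an invertible Hessian.
\end{enumerate}
\end{theorem}

The proof has three steps. First, Sard's Theorem shows that a degeneracy can occur with positive probability only if it does not respond to perturbations of $V$, at first order and, up to a form of finite rank, at second order. Transversality arguments for eigenvalues go back to Uhlenbeck \cite{Uh76}. The use of finite rank conditions, and of rapidly oscillating functions to test them, comes from Henry \cite{He05}.

Second, we convert this information into pointwise identities for the Bloch wave. Here we use an idea of Dalla Riva and Musolino \cite{DaMu13}. They place an inclusion of size $r$ at a point $p$ of each cell, and they rescale the problem so that it remains meaningful at $r=0$. The effective conductivity then changes by $r^d$ times a quantity whose value at $r=0$ is given by a limiting problem in the whole space. We treat the variations of a Bloch eigenvalue in the same way, although we need only the value at $r=0$ and not the analytic continuation proved in \cite{DaMu13}. The term which is linear in the contrast gives the intensity of the wave at $p$, and this suffices in case (S). In cases (C) and (M) we also need the polarization, which we read from the dependence of the quadratic term on the shape of the inclusion. That term is a weak contrast polarization tensor (cf.~Ammari and Kang \cite{AmKa07}, Tartar \cite{Ta90}).

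Third, these identities say that a variation of $k$ in a degenerate direction changes only the phase of the Bloch wave. We show that such a variation always has a strictly positive second derivative of the energy, which is a contradiction. This step extends to complex and vector valued waves with zeros the ground state substitution which is used at the bottom of the spectrum in \cite{KiSi87}.

In \S\ref{nota} we write the three operators in a common form, and in \S\ref{prel} we compute the variations of the eigenvalues. The small inclusions are analysed in \S\ref{incl}, and the pointwise identities are derived in \S\ref{sard}. The positivity result is in \S\ref{mass}. Theorems \ref{thm:main} and \ref{thm:morse} are proved in \S\ref{edges} and \S\ref{morse}, and \S\ref{conrem} contains some remarks.

\section{Some notation}\label{nota}

In case (C) we take the flux as the unknown. For $\lambda>0$, the map $f\mapsto e^V\nabla f$ is a bijection from the Bloch solutions of $-G\dv(e^V\nabla f)=\lambda f$ onto those of $-e^V\nabla(G\dv\psi)=\lambda\psi$ with the same quasimomentum. Its inverse is $\psi\mapsto-\lambda^{-1}G\dv\psi$. Thus we may replace $H_V$ by $-e^V\nabla G\dv$. Then in all cases
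\[
H_V=\varrho^{-1}(\D^*G\D+U)
\]
acts on functions with values in $\C^m$, according to the following table.
\[
\begin{array}{c|c|c|c|c|c|c|c}
 & m & \D & b(\xi)v & U & \varrho & \D' & b'(\xi)v\\ \hline
\text{(S)} & 1 & \nabla-iA & \xi v & V & 1 & & \\
\text{(C)} & d & \dv & \xi\cdot v & 0 & e^{-V} & \nabla\wedge & \xi\wedge v\\
\text{(M)} & 3 & \curl & \xi\times v & 0 & e^{-V} & \dv & \xi\cdot v
\end{array}
\]
Here $\D^*$ is the formal adjoint for the Lebesgue measure, the dot product is bilinear, and $(\xi\wedge v)_{\alpha\beta}\equiv\xi_\alpha v_\beta-\xi_\beta v_\alpha$. For a scalar function $\theta$ we have $\D(\theta v)=\theta\D v+b(\nabla\theta)v$, and similarly for $\D'$ and $b'$. We refer to (C) and (M) as the vector cases. In these cases,
\begin{equation}\label{perp}
\ker b'(\xi)=(\ker b(\xi))^\perp\qquad\forall\xi\in\R^d\setminus\{0\}\,.
\end{equation}
We denote by $\Pi(\xi)$ the orthogonal projection onto $\ker b(\xi)$. It equals $I-\xi\otimes\xi/|\xi|^2$ in case (C) and $\xi\otimes\xi/|\xi|^2$ in case (M).

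We set $\D_k\equiv\D+ib(k)$ and $\D'_k\equiv\D'+ib'(k)$. The operator $H(k,V)$ is self-adjoint for the scalar product $\langle u,v\rangle\equiv\int_\T\varrho\,u\cdot\overline v\,dx$, whose norm is denoted by $\|\cdot\|$. It is associated with the closed form
\[
\int_\T G\D_kv\cdot\overline{\D_kv}+U|v|^2\,dx\,,\qquad v\in\mathcal V\equiv\{v\in L^2(\T,\C^m):\D v\in L^2\}\,.
\]
In the vector cases its kernel is $\ker\D_k$. By testing with the fields $e_\alpha\partial_\beta\chi-e_\beta\partial_\alpha\chi$ in case (C), and with $\nabla\chi$ in case (M), multiplied by $e^{-ik\cdot x}$, one sees that
\begin{equation}\label{orth}
v\perp\ker\D_k\quad\Longrightarrow\quad\D'_k(\varrho v)=0\,.
\end{equation}
Hence the part of $\mathcal V$ which is orthogonal to the kernel is continuously imbedded in $H^1$, and $H(k,V)$ has a compact resolvent on the orthogonal complement of its kernel.

Let $\psi$ solve $H_V\psi=\lambda\psi$ in $\R^d$, with $\lambda\in\J$ and with no growth condition. In the vector cases we have $\D'(\varrho\psi)=0$. Together with the equation, this expresses $\Delta\psi$ as a linear combination of $\psi$ and its first derivatives with smooth coefficients. Therefore in all three cases $\psi$ is smooth, and it vanishes identically if it vanishes on a ball (Aronszajn \cite{Ar57}). We refer to the latter fact as unique continuation.

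Let now $\lambda\in\J$ be an eigenvalue of $H(k,V)$, and let $u$ be an eigenfunction with $\|u\|=1$. We denote by $R$ the reduced resolvent, which vanishes on the eigenspace and inverts $H(k,V)-\lambda$ on its orthogonal complement. We set $(\kappa,\kappa_0)\equiv(1,0)$ in case (S), and $(\kappa,\kappa_0)\equiv(\lambda,\lambda)$ in the vector cases. Then we define
\begin{align}
T_u(x)&\equiv\kappa\,\varrho(x)\re\bigl(u(x)\otimes\overline{u(x)}\bigr)\,,\label{T}\\
B_u[W]&\equiv-2\kappa^2\langle R(Wu),Wu\rangle-\kappa_0\|Wu\|^2\,.\label{B}
\end{align}
Thus $T_u(x)$ is a real symmetric $m\times m$ matrix, with $\zeta\cdot T_u\zeta=\kappa\varrho|\zeta\cdot u|^2$ for $\zeta\in\R^m$, and $B_u$ is a bounded quadratic form on the real space $L^2(\T)$. The rank of a quadratic form is that of its symmetric bilinear form.

For a band function $\lambda$, the symbols $\nabla\lambda$ and $\nabla^2\lambda$ denote the gradient and the Hessian in $k$. For $e,v\in\R^d$, the symbols $\partial_e$ and $\partial_v$ denote $e\cdot\nabla_k$ and $v\cdot\nabla_k$.

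\section{Analytic dependence of the Bloch eigenvalues}\label{prel}

The first lemma is standard (cf.~Kato \cite[Ch.~VII]{Ka76}).

\begin{lemma}\label{lem:chart}
Let $\lambda_*\in\J$ be an eigenvalue of multiplicity $\nu$ of $H(k_*,V_*)$. Then there exist an open interval $I\subseteq\J$ containing $\lambda_*$, a neighbourhood of $(k_*,V_*)$ in $\R^d\times C^1(\T)$, and real analytic maps $u_1,\dots,u_\nu$ and $M$ from this neighbourhood to $\mathcal V$ and to the Hermitian $\nu\times\nu$ matrices, with the following property. The $u_\alpha(k,V)$ form an orthonormal basis of the spectral subspace of $H(k,V)$ for $I$, and
\[
H(k,V)u_\beta=\sum_{\alpha=1}^\nu M_{\alpha\beta}u_\alpha\,.
\]
If $\nu=1$ and $V$ is smooth, then the eigenfunction depends smoothly on $k$ in every $C^l(\T)$, and $R$ depends smoothly on $k$ in the operator norm of $L^2$.
\end{lemma}

\begin{proof}
The substitution $v\mapsto\varrho^{1/2}v$ preserves $\mathcal V$ and makes the scalar product independent of $V$. The resulting forms are bounded on $\mathcal V$, coercive up to a multiple of the $L^2$ norm, and real analytic in $(k,V)$. Since inversion of operators is analytic, so is the Riesz projection associated with a small circle around $\lambda_*$. We apply this projection to a basis of the eigenspace and we orthonormalize. The contour integral for $R$ gives its dependence on $k$. Finally, for $\nu=1$ the eigenfunction solves the elliptic system described in \S\ref{nota}, whose coefficients are smooth in $(x,k)$, and elliptic regularity gives the remaining assertion.
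\end{proof}

We call such a family a \emph{chart}. For each $\nu$, consider the triples $(k,V,\lambda)$ such that $V$ is as in \eqref{random} and $\lambda\in\J$ is an eigenvalue of $H(k,V)$ of multiplicity exactly $\nu$. They form a separable metric space, and so they are covered by countably many charts of size $\nu$. We fix these charts. At each triple we have $M=\lambda I$ in the corresponding chart.

In a chart we set
\[
f(k,c,V)\equiv|c|^{-2}M(k,V)c\cdot\overline c\qquad\forall c\in\C^\nu\setminus\{0\}\,.
\]
If $\nu=1$, then $f$ is the band function $\lambda(k,V)$. In this case we write $u_k$ for the eigenfunction and $T_k$, $B_k$ for $T_{u_k}$, $B_{u_k}$.

\begin{lemma}\label{lem:var}
Let $V$ be smooth and let $M(k,V)=\lambda I$. Let $|c|=1$ and $u\equiv\sum_\alpha c_\alpha u_\alpha(k,V)$. Then the following statements hold for real $W\in C^\infty(\T)$.
\begin{enumerate}
\item[(i)] $d_Vf[W]=\int_\T W\tr T_u\,dx$.
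\item[(ii)] The quadratic form $d_V^2f[W,W]-B_u[W]$ has finite rank. If $\nu=1$, it equals $2\kappa_0\langle Wu,u\rangle^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We replace $V$ by $V+sW$, we set $u(s)\equiv\sum_\alpha c_\alpha u_\alpha(k,V+sW)$, and we denote by a prime the derivative at $s=0$. Differentiation of the equation in Lemma \ref{lem:chart} gives
\[
(H(k,V)-\lambda)u'=-\kappa Wu+\sum_\alpha(M'c)_\alpha u_\alpha\,.
\]
The scalar product with $u$ yields $f'=\kappa\langle Wu,u\rangle$, which is (i). We also obtain $u'=-\kappa R(Wu)+h$, where $h$ belongs to the eigenspace and depends linearly on $W$. Since $u(s)$ is normalized, we have
\[
f(k,c,V+sW)-\lambda=\int_\T G\D_ku(s)\cdot\overline{\D_ku(s)}+(U_s-\lambda\varrho_s)|u(s)|^2\,dx\,,
\]
where $U_s$ and $\varrho_s$ correspond to $V+sW$. The first two derivatives of $U_s-\lambda\varrho_s$ at $s=0$ are $\kappa\varrho W$ and $-\kappa_0\varrho W^2$. The terms containing $u''$ vanish, because $u$ is an eigenfunction. Therefore
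\[
\begin{split}
f''&=-\kappa_0\|Wu\|^2+4\kappa\re\langle Wu,u'\rangle+2\langle(H(k,V)-\lambda)u',u'\rangle\\
&=B_u[W]+4\kappa\re\langle Wu,h\rangle\,.
\end{split}
\]
The last term has finite rank. If $\nu=1$, then $h=\beta u$. The normalization gives $\re\beta=0$ in case (S) and $\re\beta=\frac12\langle Wu,u\rangle$ in the vector cases, and (ii) follows.
\end{proof}

\section{A periodic set of small inclusions and the limiting problem}\label{incl}

By Lemma \ref{lem:var}, the first variation detects only the trace of $T_u$. We now show that in the vector cases the second variation detects the whole matrix. Let $p\in\R^d$ and let $w\in C_c^\infty(\R^d)$ be real. For small $r>0$ we introduce the periodic set of inclusions with profile $w$,
\[
W_{p,r}(x)\equiv\sum_{a\in\Gamma}w\Bigl(\frac{x-p-a}{r}\Bigr)\,.
\]
The functions $r^{-d/2}W_{p,r}$ are bounded in $L^2(\T)$ and converge weakly to $0$ as $r\to0$. We denote by $\hat w$ the unitary Fourier transform of $w$.

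\begin{proposition}\label{prop:incl}
In the vector cases we have
\begin{equation}\label{limit}
\lim_{r\to0^+}r^{-d}B_u[W_{p,r}]=\int_{\R^d}\tr\bigl((2\Pi(\xi)-I)T_u(p)\bigr)|\hat w(\xi)|^2\,d\xi\,.
\end{equation}
In a chart with $\nu=1$, the convergence holds together with all derivatives in $k$.
\end{proposition}

\begin{proof}
Let $P$ be the orthogonal projection onto $\ker\D_k$. The operator $R+\lambda^{-1}P$ is compact, and thus
\begin{equation}\label{split}
B_u[W_{p,r}]=2\lambda\langle P(W_{p,r}u),W_{p,r}u\rangle-\lambda\|W_{p,r}u\|^2+o(r^d)\,.
\end{equation}
Let $Q$ be a periodicity cell which has $0$ in its interior. We set
\[
g_r(z)\equiv\bigl(P(W_{p,r}u)\bigr)(p+rz)\qquad\forall z\in r^{-1}Q\,,
\]
and $g_r\equiv0$ elsewhere. These functions are bounded in $L^2(\R^d)$. By \eqref{orth}, in the interior of $r^{-1}Q$ they satisfy
\[
\left\{
\begin{array}{l}
(\D+irb(k))g_r=0\,,\\[2pt]
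(\D'+irb'(k))\bigl[\varrho(p+rz)\bigl(w(z)u(p+rz)-g_r(z)\bigr)\bigr]=0\,.
\end{array}
\right.
\]
This system is meaningful at $r=0$, and each weak limit point $g_0\in L^2(\R^d)$ of $g_r$ solves the limiting problem
\[
\D g_0=0\,,\qquad\D'\bigl(w\,u(p)-g_0\bigr)=0\qquad\text{in }\R^d\,.
\]
By \eqref{perp}, its only solution is given by $\hat g_0(\xi)=\hat w(\xi)\Pi(\xi)u(p)$. Hence $g_r$ converges weakly to $g_0$, and
\[
\begin{split}
r^{-d}\lambda\langle P(W_{p,r}u),W_{p,r}u\rangle
&=\lambda\int_{\R^d}\varrho(p+rz)w(z)\,g_r(z)\cdot\overline{u(p+rz)}\,dz\\
&\longrightarrow\int_{\R^d}\tr\bigl(\Pi(\xi)T_u(p)\bigr)|\hat w(\xi)|^2\,d\xi\,.
\end{split}
\]
Moreover, $r^{-d}\lambda\|W_{p,r}u\|^2$ tends to $\tr T_u(p)\int|\hat w|^2\,d\xi$. Then \eqref{limit} follows from \eqref{split}.

If $\nu=1$, then \eqref{B} and Lemma \ref{lem:chart} show that each derivative in $k$ of $r^{-d}B_k[W_{p,r}]$ is locally bounded, uniformly in $r$. The last assertion follows by the Ascoli--Arzel\`a Theorem.
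\end{proof}

\section{Identities which hold almost surely}\label{sard}

We write $\partial_n$ for the derivative with respect to the variable $t_n$ in \eqref{random}.

\begin{lemma}\label{lem:sard}
Let $F(y,V)$ be a smooth real function on an open subset of $\R^N\times C^1(\T)$. Then almost surely the following holds. At every $y$ such that $F(y,V)=0$ and $\nabla_yF(y,V)=0$, we have $\partial_nF(y,V)=0$ for all $n$, and the infinite matrix $(\partial_n\partial_lF(y,V))_{n,l}$ has rank at most $N$.
\end{lemma}

\begin{proof}
Each of the exceptional sets below is the projection of a locally closed subset of $\R^N\times[-1,1]^{\mathbb N}$. Thus it is $\sigma$-compact, and Fubini's Theorem applies to it.

We fix $n$, and we consider the set of those $t$ for which there exists $y$ with $F=0$, $\nabla_yF=0$, and $\partial_nF\ne0$. We freeze all the variables $t_l$ with $l\ne n$. By the Implicit Function Theorem, the set $\{F=0,\ \partial_nF\ne0\}$ is covered by countably many smooth graphs $t_n=\tau(y)$ on which $F$ vanishes. On such a graph, $\nabla_yF=0$ means that $\nabla\tau=0$. By Sard's Theorem, the corresponding values of $t_n$ form a null set. This proves the first assertion.

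Next we fix two sets $E$, $E'$ of $N+1$ indices. We consider the set of those $t$ for which there exists $y$ with
\[
\partial_nF=0\quad\forall n\in E\,,\qquad\det(\partial_l\partial_nF)_{n\in E,\,l\in E'}\ne0\,.
\]
We freeze the variables $t_l$ with $l\notin E'$. By the Implicit Function Theorem, the vector $(t_l)_{l\in E'}\in\R^{N+1}$ is locally a smooth function of $y\in\R^N$, and so it belongs to a null set. There are countably many choices of $E$ and $E'$, and the second assertion follows from the first.
\end{proof}

We apply the lemma to three functions, whose critical zeros describe the degeneracies which we want to exclude.

\begin{proposition}\label{prop:id}
In each of the three cases, the following statements hold almost surely.
\begin{enumerate}
\item[(i)] Let $\lambda$ be an edge, and let $u$, $\tilde u$ be normalized eigenfunctions of $H(k,V)$, $H(\tilde k,V)$ for $\lambda$. Then $T_u=T_{\tilde u}$ on $\T$, and $B_u-B_{\tilde u}$ has finite rank.
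\item[(ii)] Let $\lambda(k)\in\J$ be a simple eigenvalue and let $e\in\R^d$. Assume that $\nabla\lambda(k)=0$ and $\nabla^2\lambda(k)e=0$. Then $\partial_eT_k=0$ on $\T$, and $\partial_eB_k$ has finite rank.
\item[(iii)] If in addition $v\in\R^d$ satisfies $\nabla^2\lambda(k)v=\nabla\partial_e^2\lambda(k)$, then $(\partial_e^2-\partial_v)T_k=0$ on $\T$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each pair of charts, possibly equal, we set
\[
F_1(k,c,\tilde k,\tilde c,V)\equiv f(k,c,V)-\tilde f(\tilde k,\tilde c,V)\,.
\]
For each chart with $\nu=1$ we set
\[
F_2(k,e,V)\equiv\partial_e\lambda(k,V)\,,\qquad F_3(k,e,v,V)\equiv(\partial_e^2-\partial_v)\lambda(k,V)\,.
\]
In each case $y$ denotes the list of all the variables other than $V$. Almost surely, the conclusion of Lemma \ref{lem:sard} holds for all these countably many functions. We fix such a $V$.

In the situation of (i), let $c$ and $\tilde c$ be the coordinates of $u$ and $\tilde u$. Since there is no spectrum on one side of $\lambda$, the matrix $M(\cdot,V)-\lambda I$ is semidefinite, with a fixed sign, near $k$. Hence $f(\cdot,\cdot,V)$ has a local extremum at $(k,c)$, with value $\lambda$. The same holds for $\tilde f$, and so $F_1=0$ and $\nabla_yF_1=0$. In the situation of (ii) we have
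\[
F_2=0\,,\qquad\nabla_eF_2=\nabla\lambda=0\,,\qquad\nabla_kF_2=\nabla^2\lambda\,e=0\,.
\]
In the situation of (iii) we have $F_3=0$ and
\[
\nabla_vF_3=-\nabla\lambda=0\,,\qquad\nabla_eF_3=2\nabla^2\lambda\,e=0\,,\qquad\nabla_kF_3=\nabla\partial_e^2\lambda-\nabla^2\lambda\,v=0\,.
\]
Thus, in each situation, the first variation of the function $F_j$ in $V$ vanishes on the trigonometric polynomials, and the second variation has finite rank on them.

Let $(S,B)$ denote, respectively,
\[
(T_u-T_{\tilde u},\,B_u-B_{\tilde u})\,,\qquad(\partial_eT_k,\,\partial_eB_k)\,,\qquad\bigl((\partial_e^2-\partial_v)T_k,\,(\partial_e^2-\partial_v)B_k\bigr)\,.
\]
Lemma \ref{lem:var} (i) gives $\tr S=0$ on $\T$. By Lemma \ref{lem:var} (ii), the form $B$ differs from the second variation by a form of finite rank. Here we use that the derivatives in $k$ of $2\kappa_0\langle Wu_k,u_k\rangle^2$ are finite sums of products of linear functionals of $W$. Since $B$ is bounded on $L^2(\T)$, it follows by density that it has finite rank on $L^2(\T)$.

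In case (S) we have $m=1$, and so $S=0$. In the vector cases, we note that a bounded form of finite rank tends to $0$ along a weakly null sequence. Hence $r^{-d}B[W_{p,r}]\to0$. By Proposition \ref{prop:incl}, by the formulas for $\Pi$, and by the equality $\tr S=0$, we obtain
\[
\int_{\R^d}\frac{\xi\cdot S(p)\xi}{|\xi|^2}\,|\hat w(\xi)|^2\,d\xi=0
\]
for all $p$ and all real $w\in C_c^\infty(\R^d)$. By density, this holds for all real $w\in L^2(\R^d)$. By concentrating $\hat w$ near a pair of points $\pm\xi_0$, we find $\xi_0\cdot S(p)\xi_0=0$ for all $\xi_0\ne0$. Since $S(p)$ is symmetric, it vanishes.
\end{proof}

\section{A positivity theorem for variations of the phase}\label{mass}

In this section $V$ is an arbitrary real smooth function. We assume that $\lambda(k)\in\J$ is a simple eigenvalue, and that $e\in\R^d\setminus\{0\}$ satisfies $\partial_e\lambda(k)=0$. At this point $k$ we set
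\begin{equation}\label{psi}
\begin{aligned}
u&\equiv u_k\,,&\varphi&\equiv\partial_eu_k\,,\\
\psi&\equiv e^{ik\cdot x}u\,,\qquad&\dot\psi&\equiv\partial_e(e^{ik\cdot x}u_k)=e^{ik\cdot x}\bigl(\varphi+i(e\cdot x)u\bigr)\,.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:ucp}
The function $\dot\psi$ solves $H_V\dot\psi=\lambda(k)\dot\psi$ in $\R^d$. There is no ball on which it is a constant multiple of $\psi$.
\end{lemma}

\begin{proof}
The equation follows by differentiation in $k$, because $\partial_e\lambda(k)=0$. If $\dot\psi=c\psi$ on a ball, then the same equality holds in $\R^d$ by unique continuation. Thus $\varphi=(c-ie\cdot x)u$. This is impossible, since $\varphi$ and $u$ are periodic, $u\ne0$, and $e\ne0$.
\end{proof}

\begin{theorem}\label{thm:pos}
Assume that for all $x\in\T$ and all $\zeta\in\R^m$ we have
\begin{gather}
\re\bigl((\zeta\cdot\varphi(x))\,\overline{\zeta\cdot u(x)}\bigr)=0\,,\label{h1}\\
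\zeta\cdot u(x)=0\quad\Longrightarrow\quad\zeta\cdot\varphi(x)=0\,.\label{h2}
\end{gather}
Then $\partial_e^2\lambda(k)>0$.
\end{theorem}

\begin{proof}
We fix $x$, and we consider the real subspace $Z\equiv\{\zeta\cdot u(x):\zeta\in\R^m\}$ of $\C$. By \eqref{h2}, there is a real linear map $L$ from $Z$ to $\C$ such that $\zeta\cdot\varphi(x)=L(\zeta\cdot u(x))$ for all $\zeta$. By \eqref{h1}, we have $\re(\overline zLz)=0$ on $Z$. Whether $Z$ is a line or the whole plane, this means that $L$ is the multiplication by a purely imaginary number. Consequently,
\begin{equation}\label{tau}
\varphi=0\quad\text{on }\{u=0\}\,,\qquad\varphi=i\tau u\quad\text{on }\{u\ne0\}\,,
\end{equation}
where $\tau\equiv|u|^{-2}\im(\varphi\cdot\overline u)$ is real and smooth on $\{u\ne0\}$. The function $\tau$ may be unbounded.

For $s\in\R$ and $g\in H^1(\T,\C^m)$ we set
\[
Q_s(g)\equiv\int_\T G\D_{k+se}g\cdot\overline{\D_{k+se}g}+(U-\lambda(k)\varrho)|g|^2\,dx\,.
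\]
The sesquilinear form of $Q_0$ vanishes when one of its arguments is $u$. Hence, for a smooth curve $g(s)$ in $H^1$ with $g(0)=u$ and $g'(0)=g_1$, the coefficient of $s^2$ in $Q_s(g(s))$ depends only on $g_1$. It equals
\[
\begin{split}
\Phi(g_1)\equiv Q_0(g_1)&+2\re\int_\T G\D_kg_1\cdot\overline{ib(e)u}+G\D_ku\cdot\overline{ib(e)g_1}\,dx\\
&+\int_\T Gb(e)u\cdot\overline{b(e)u}\,dx\,,
\end{split}
\]
and $\Phi$ is continuous on $H^1$. We use two curves. For $g(s)=u_{k+se}$ we have $Q_s(g(s))=\lambda(k+se)-\lambda(k)$, and thus
\begin{equation}\label{Phi1}
\Phi(\varphi)=\tfrac12\partial_e^2\lambda(k)\,.
\end{equation}
For $g(s)=e^{is\eta}u$, with $\eta\in C^\infty(\T)$ real, we have $|g(s)|=|u|$ and
\[
\D_{k+se}g(s)=e^{is\eta}\bigl(\D_ku+is\,b(e+\nabla\eta)u\bigr)\,.
\]
Therefore
\begin{equation}\label{Phi2}
\Phi(i\eta u)=\int_\T Gb(e+\nabla\eta)u\cdot\overline{b(e+\nabla\eta)u}\,dx\,.
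\end{equation}

We now truncate $\varphi$. Let $\chi$ be a smooth real function on $[0,+\infty[$ which vanishes near $0$ and equals $1$ on $[1,+\infty[$. For $\delta>0$ we set
\[
\varphi_\delta\equiv\chi(|\varphi|^2/\delta^2)\,\varphi\,.
\]
We have $|\nabla\varphi_\delta|\le C|\nabla\varphi|$ with $C$ independent of $\delta$, and $\nabla\varphi=0$ almost everywhere on $\{\varphi=0\}$. By dominated convergence, $\varphi_\delta\to\varphi$ in $H^1$ as $\delta\to0$. By \eqref{tau}, the support of $\varphi_\delta$ is a compact subset of $\{u\ne0\}$, and $\varphi_\delta=i\tau_\delta u$ with a real function $\tau_\delta\in C^\infty(\T)$.

Let $\mathbb B$ be a small ball on whose closure $u$ does not vanish. Then $\tau_\delta=|u|^{-2}\im(\varphi_\delta\cdot\overline u)$ converges to $\tau$ in $H^1(\mathbb B)$. We set $\theta\equiv e\cdot x+\tau$ on $\mathbb B$. Since the integrand in \eqref{Phi2} is non-negative, \eqref{Phi1} gives
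\[
\tfrac12\partial_e^2\lambda(k)=\lim_{\delta\to0}\Phi(i\tau_\delta u)\ge\int_{\mathbb B}Gb(\nabla\theta)u\cdot\overline{b(\nabla\theta)u}\,dx\,.
\]

Suppose that the last integral vanishes. Then $b(\nabla\theta)u=0$ on $\mathbb B$. In case (S), this says that $\nabla\theta=0$. In the vector cases, we use that $\dot\psi=i\theta\psi$ on $\mathbb B$, by \eqref{psi} and \eqref{tau}. Both $\psi$ and $\dot\psi$ solve the equation, and so $\D'(\varrho\psi)=\D'(\varrho\theta\psi)=0$. It follows that $b'(\nabla\theta)u=0$, and \eqref{perp} again gives $\nabla\theta=0$. In all cases $\dot\psi$ is then a constant multiple of $\psi$ on $\mathbb B$, contrary to Lemma \ref{lem:ucp}.
\end{proof}

\section{Generic regularity of the spectral edges}\label{edges}

\begin{proposition}\label{prop:none}
Almost surely, there is no simple eigenvalue $\lambda(k)\in\J$ for which the system
\begin{equation}\label{system}
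\nabla\lambda(k)=0\,,\qquad\nabla^2\lambda(k)e=0\,,\qquad\nabla^2\lambda(k)v=\nabla\partial_e^2\lambda(k)
\end{equation}
holds with some $e\in\R^d\setminus\{0\}$ and $v\in\R^d$.
\end{proposition}

\begin{proof}
Let $V$ satisfy the conclusions of Proposition \ref{prop:id}, and assume that \eqref{system} holds. We recall that $\zeta\cdot T_k\zeta=\kappa\varrho|\zeta\cdot u_k|^2$, where $\kappa$ is either $1$ or $\lambda(k)$. Since $\partial_e\kappa=0$, the equality $\partial_eT_k=0$ gives \eqref{h1}. If $\zeta\cdot u(x)=0$, then the function $|\zeta\cdot u_k(x)|^2$ and its gradient in $k$ vanish at the point under consideration. Hence
\[
0=\zeta\cdot\bigl((\partial_e^2-\partial_v)T_k(x)\bigr)\zeta=2\kappa\varrho(x)|\zeta\cdot\varphi(x)|^2\,,
\]
which gives \eqref{h2}. By Theorem \ref{thm:pos} we have $\partial_e^2\lambda(k)>0$, and this contradicts the second equation of \eqref{system}.
\end{proof}

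\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $V$ satisfy the conclusions of Propositions \ref{prop:id} and \ref{prop:none}.

We begin with (ii). Let a simple eigenvalue have a local extremum at $k$, and let $K$ be the kernel of $\nabla^2\lambda(k)$. For $e\in K$, the function $s\mapsto\lambda(k+se)$ has an extremum at $0$ and its second derivative vanishes there. Hence $\partial_e^3\lambda(k)=0$. By polarization, the third differential of $\lambda$ vanishes on $K\times K\times K$. Thus, for $e\in K$, the vector $\nabla\partial_e^2\lambda(k)$ belongs to $K^\perp$, which is the range of $\nabla^2\lambda(k)$. So \eqref{system} holds for some $v$, and Proposition \ref{prop:none} forces $K=\{0\}$. An invertible Hessian at an extremum is definite.

We turn to (i). Let $\lambda$ be an edge, and let $u$ be a normalized eigenfunction of $H(k,V)$ for $\lambda$. We choose $x\in\T$ and $\zeta\in\R^m$ with $\zeta\cdot u(x)\ne0$. If the eigenspace had dimension at least two, it would contain a normalized $\tilde u$ with $\zeta\cdot\tilde u(x)=0$. Then $T_u(x)\ne T_{\tilde u}(x)$, contrary to Proposition \ref{prop:id} (i). This proves condition (a) of Definition \ref{def:edge}. Each $k$ at which the edge is attained is a local extremum, and so (c) follows from (ii). These points are isolated and form a closed subset of $\R^d/\Gamma^*$, whence (b).

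It remains to prove the statement on category. For an integer $q\ge1$, let $\J_q\equiv[-q,q]$ in case (S) and $\J_q\equiv[1/q,q]$ in the vector cases. We say that $\lambda\in\J_q\cap\sigma(H_V)$ is a \emph{$q$-edge} if $]\lambda-1/q,\lambda[$ or $]\lambda,\lambda+1/q[$ does not meet $\sigma(H_V)$. We say that an eigenvalue $\lambda\in\J_q$ of $H(k,V)$ is \emph{$q$-isolated} if it is simple and has distance at least $1/q$ from the rest of the spectrum of $H(k,V)$. Let $\mathcal E_q$ be the set of those $V$ which satisfy one of the following two conditions.
\begin{enumerate}
\item[(1)] Some $q$-edge is a multiple eigenvalue of some $H(k,V)$.
\item[(2)] Some $q$-isolated eigenvalue satisfies \eqref{system} with $|e|=1$ and $|v|\le q$.
\end{enumerate}
The variables $k$ (modulo $\Gamma^*$), $\lambda$, $e$, $v$ range over compact sets. Hence Lemma \ref{lem:chart} shows that $\mathcal E_q$ is closed in $C^\infty(\T)$. It has probability zero for every $V_0$ and for arbitrarily small $\{\delta_n\}$, and so its interior is empty. By Baire's Theorem, the complement of $\bigcup_q\mathcal E_q$ is a dense $G_\delta$ set. On this set (i) and (ii) hold by the arguments above.
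\end{proof}

\section{The band functions of $-\Delta+V$}\label{morse}

In this section $H_V=-\Delta+V$. For a normalized eigenfunction $u$ of $H(k,V)$ we set
\[
\psi\equiv e^{ik\cdot x}u\,,\qquad\rho\equiv|\psi|^2=T_u\,,\qquad j\equiv\im(\overline\psi\nabla\psi)\,.
\]
The finite rank statements of Proposition \ref{prop:id} give information on the current $j$.

\begin{lemma}\label{lem:grad}
Almost surely, the following equalities hold on $\R^d$ for all $\zeta\in\R^d$. In the situation of Proposition \ref{prop:id} {\rm(i)} we have $|\zeta\cdot\nabla\psi|^2=|\zeta\cdot\nabla\tilde\psi|^2$. In the situation of Proposition \ref{prop:id} {\rm(ii)} we have $\partial_e|\zeta\cdot\nabla\psi|^2=0$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:main}, we may assume that all the eigenvalues involved are simple. By continuity and homogeneity, it suffices to take $\zeta=\gamma/|\gamma|$ with $\gamma\in\Gamma^*\setminus\{0\}$. We let $h\to0^+$ through values such that $\zeta/h\in\Gamma^*$. We set
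\[
E_\pm\equiv e^{\pm i\zeta\cdot x/h}\,,\qquad D\equiv\zeta\cdot(k-i\nabla)\,,\qquad X_\pm\equiv\pm2hD+h^2(H(k,V)-\lambda)\,.
\]
For smooth $g$ we have $(H(k,V)-\lambda)(E_\pm g)=h^{-2}E_\pm(1+X_\pm)g$, and therefore
\[
(H(k,V)-\lambda)\Bigl(h^2E_\pm\sum_{l=0}^4(-X_\pm)^lg\Bigr)=E_\pm g+O(h^5)\qquad\text{in }L^2(\T)\,.
\]
We apply $R$ to this equality. The component along $u$ of the function in parentheses is smaller than any power of $h$, and so
\[
\sum_\pm\langle R(E_\pm g),E_\pm g\rangle=2h^2\|g\|^2+2h^4\bigl(4\|Dg\|^2-\langle(H(k,V)-\lambda)g,g\rangle\bigr)+O(h^5)\,.
\]
We take $g=\chi u$, with $\chi\in C^\infty(\T)$ real. Integration by parts gives
\[
\langle(H(k,V)-\lambda)g,g\rangle=\int_\T|\nabla\chi|^2\rho\,dx\,,\qquad
\|Dg\|^2=\int_\T\chi^2|\zeta\cdot\nabla\psi|^2-\rho\,\chi(\zeta\cdot\nabla)^2\chi\,dx\,.
\]
By \eqref{B} and by the parallelogram identity, we conclude that
\begin{equation}\label{wkb}
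\begin{split}
B_u[\chi\cos(\zeta\cdot x/h)]&+B_u[\chi\sin(\zeta\cdot x/h)]\\
&=\int_\T a_h\,\rho\,dx-8h^4\int_\T\chi^2|\zeta\cdot\nabla\psi|^2\,dx+O(h^5)\,,
\end{split}
\end{equation}
where $a_h\equiv-2h^2\chi^2+2h^4|\nabla\chi|^2+8h^4\chi(\zeta\cdot\nabla)^2\chi$ does not depend on $k$ or $u$. By Lemma \ref{lem:chart}, the remainder is $O(h^5)$ together with its first derivatives in $k$.

Now let $B$ be $B_u-B_{\tilde u}$ or $\partial_eB_k$. The symmetric operator associated with $B_u$ is $W\mapsto-2\re(\overline uR(Wu))$. By elliptic regularity, this operator and its derivatives in $k$ preserve $C^\infty(\T)$. Since $B$ has finite rank, the range of its operator consists of smooth functions. Thus $B[W]$ is a finite sum of products of integrals of $W$ against smooth functions. Its values at the two oscillating functions in \eqref{wkb} are then smaller than any power of $h$.

We take the difference of \eqref{wkb} for $u$ and $\tilde u$, or its derivative $\partial_e$. The term containing $a_h$ disappears by Proposition \ref{prop:id}. Hence the remaining coefficient of $h^4$ vanishes for every $\chi$, and the lemma follows.
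\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:morse}]
Let $V$ satisfy the conclusions of Propositions \ref{prop:id} and \ref{prop:none} and of Lemma \ref{lem:grad}.

Let $\psi$ and $\tilde\psi$ be normalized Bloch waves at the same edge. They have the same $\rho$, and
\[
\rho\,|\zeta\cdot\nabla\psi|^2=\tfrac14(\zeta\cdot\nabla\rho)^2+(\zeta\cdot j)^2\,.
\]
Thus Lemma \ref{lem:grad} gives $\tilde j=\pm j$ at each point. We can choose a ball on which $\rho>0$ and the sign is constant. Since $j/\rho$ is the gradient of the phase, $\tilde\psi$ is a constant multiple of $\psi$ or of $\overline\psi$ on this ball. The equation has real coefficients, and by unique continuation the same relation holds in $\R^d$. This proves (i).

To prove (ii), suppose that $\lambda(k)$ is simple, that $\nabla\lambda(k)=0$, and that $\nabla^2\lambda(k)e=0$ with $e\ne0$. Then $\partial_e\rho=0$. Hence, on a ball where $\psi\ne0$, we have $\dot\psi=i\theta\psi$ with $\theta$ real and smooth. By Lemma \ref{lem:grad},
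\[
0=2\re\bigl((\zeta\cdot\nabla\overline\psi)\,\zeta\cdot\nabla(i\theta\psi)\bigr)=2(\zeta\cdot\nabla\theta)(\zeta\cdot j)\qquad\forall\zeta\in\R^d\,.
\]
By Lemma \ref{lem:ucp}, there is a smaller ball on which $\nabla\theta\ne0$, and so $j=0$ there. Then $\psi$ is a constant multiple of $\overline\psi$ on that ball, and hence in $\R^d$. It follows that $2k\in\Gamma^*$. By complex conjugation and $\Gamma^*$-periodicity, the band function is even with respect to the point $k$, and its third derivatives vanish at $k$. Thus \eqref{system} holds with $v=0$, contrary to Proposition \ref{prop:none}.

For the statement on category, we add two closed sets to $\mathcal E_q$. The first consists of those $V$ for which a $q$-edge is attained at points $k$, $k'$ such that both $k+k'$ and $k-k'$ have distance at least $1/q$ from $\Gamma^*$. The second consists of those $V$ for which a $q$-isolated eigenvalue has a degenerate critical point. Then we conclude as in \S\ref{edges}.
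\end{proof}

\section{Concluding remarks and extensions}\label{conrem}

The choice of the space $C^\infty(\T)$ is not essential. The conditions which define $\mathcal E_q$ are closed in $C^1(\T)$, and smooth functions are dense. Hence the conclusions of Theorems \ref{thm:main} and \ref{thm:morse} hold on a dense $G_\delta$ subset of $C^l(\T)$ for each integer $l\ge1$. In case (S), Lemma \ref{lem:chart} holds with $L^\infty(\T)$ in place of $C^1(\T)$, with eigenfunctions which depend smoothly on $k$ in $C^1(\T)$. In this case the proof of Theorem \ref{thm:main} needs no further regularity. So it applies to every $V_0\in L^\infty(\T)$, and it gives a dense $G_\delta$ subset of $C^0(\T)$ and of $L^\infty(\T)$.

As a consequence of Theorem \ref{thm:main} and of the Morse Lemma, for a generic potential in case (S) the increment of the integrated density of states at distance $s$ from any edge, on the side of the spectrum, is asymptotic to a positive multiple of $s^{d/2}$. Likewise, the non-degeneracy hypotheses recalled in \S\ref{introd} hold at all the edges simultaneously.

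The example of \cite{Sh05} shows that genericity cannot be dropped from Theorem \ref{thm:main}. The argument does not conflict with the discrete counterexample of \cite{FiKa18}, because Lemma \ref{lem:ucp} relies on unique continuation, which fails on graphs.

Finally, we have made no assertion about band crossings in the interior of the spectrum. Nor have we treated two-phase composites in which only the interface is allowed to move. In that setting the first variation gives information only on the interface, and a further argument would be needed to reach the hypotheses of Theorem \ref{thm:pos}.

\end{document}
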